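\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{setup}{Set up}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\class}[1]{\mathcal{#1}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\GP}{\mathcal{GP}}
\newcommand{\GI}{\mathcal{GI}}
\newcommand{\homcx}{\mathit{Hom}}

\begin{document}

\title{Stable module categories beyond duality pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gillespie attached injective, projective and flat abelian model structures to each complete duality pair of modules. We replace the duality pair by an arbitrary class of modules over an arbitrary ring. The flat model structure always exists. The other two exist if the weak Vop\v{e}nka principle holds, and in the presence of a strongly compact cardinal this principle is also necessary. The obstruction reaches the classical theory. If there is a strongly compact cardinal but only a set of measurable cardinals, then some module over some ring has no Gorenstein projective precover and no Ding projective precover. Such precovers always exist if there is a proper class of $2$-strong cardinals. So, relative to large cardinals, the existence of Gorenstein projective precovers is independent of ZFC.
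\end{abstract}

\maketitle

\section{Introduction}

Our aim is to find out how much of relative Gorenstein homological algebra survives without a duality pair. This leads to the question of whether Gorenstein projective precovers exist over every ring, which we show to be independent of ZFC, relative to large cardinals.

Duality pairs $(\class{L},\class{A})$ are due to Holm and J\o rgensen~\cite{HJ}. Gillespie~\cite[Theorem~1.2]{G} showed that over a commutative ring a \emph{complete} duality pair, meaning one that is both perfect and symmetric, gives three abelian model structures. The third required the relative Gorenstein flat modules to be closed under extensions. Following work of \v{S}aroch and \v{S}\v{t}ov\'{\i}\v{c}ek~\cite{SS} and of Estrada, Iacob and P\'erez~\cite{EIP}, Gillespie and Iacob~\cite{GI} removed this requirement, as well as commutativity. Their injective and flat model structures exist for any class which contains the injectives and is filtered by a set of its members. Their Gorenstein projective model structure still depends on symmetry.

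Without symmetry one meets a well known open problem. It has not been known whether the Gorenstein projective modules, or the Ding projective modules, form a precovering class over every ring; see~\cite{Cox3,BP} for recent accounts. Cox~\cite{Cox1} deduced a positive answer, for all the relative versions, from Vop\v{e}nka's principle. Cort\'es-Izurdiaga and \v{S}aroch~\cite{CIS} obtained the Gorenstein projective case from a proper class of strongly compact cardinals. A positive answer would also follow from~\cite{SS} if all Gorenstein projective modules were Gorenstein flat, but Zhang~\cite{Z} has shown that they need not be.

We now give the definitions and state our results. Modules are left modules unless we say otherwise.

\begin{definition}\label{def-main}
Let $R$ be a ring. Let $\class{B}$ be a class of right modules containing the injectives, and let $\class{X}$ be a class of left modules containing the projectives.
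\begin{enumerate}
\item The \textbf{Gorenstein $\class{B}$-injective} modules are the cycles of exact complexes $I$ of injective right modules with $\Hom_R(B,I)$ exact for all $B\in\class{B}$. They form the class $\GI_{\class{B}}$.
\item The \textbf{Gorenstein $\class{X}$-projective} modules are the cycles of exact complexes $P$ of projectives with $\Hom_R(P,X)$ exact for all $X\in\class{X}$. They form the class $\GP_{\class{X}}$.
\item The \textbf{Gorenstein $\class{B}$-flat} modules are the cycles of exact complexes $F$ of flat modules with $B\otimes_RF$ exact for all $B\in\class{B}$.
\end{enumerate}
\end{definition}

The modules of~\cite{G} are the case $\class{X}=\class{L}$, $\class{B}=\class{A}$. Taking for $\class{X}$ the projective modules gives the Gorenstein projectives, and taking the flat modules gives the Ding projectives.

The \emph{weak Vop\v{e}nka principle} (WVP) denies the existence of graphs $\Gamma_\alpha$, one for each ordinal, with exactly one homomorphism $\Gamma_\alpha\to\Gamma_\beta$ when $\alpha\geq\beta$ and none when $\alpha<\beta$. By Wilson's theorem~\cite{W} its consistency strength lies far below that of Vop\v{e}nka's principle or of a strongly compact cardinal. The $2$-strong cardinals, recalled in Section~\ref{sec-cotorsion}, are weaker still.

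\begin{theorem}\label{thm-main}
Let $R$, $\class{B}$ and $\class{X}$ be as in Definition~\ref{def-main}.
\begin{enumerate}
\item Assume WVP. The right $R$-modules carry an abelian model structure with all objects cofibrant and with $\GI_{\class{B}}$ as the fibrant objects. The trivially fibrant objects are the injectives.
\item Assume WVP. The left $R$-modules carry an abelian model structure with all objects fibrant and with $\GP_{\class{X}}$ as the cofibrant objects. The trivially cofibrant objects are the projectives. If $\class{X}$ is the class of projectives, or is closed under pure submodules and direct limits, then WVP may be replaced by a proper class of $2$-strong cardinals.
\item With no further assumption, the left $R$-modules carry a cofibrantly generated abelian model structure whose cofibrant, trivially cofibrant and fibrant objects are the Gorenstein $\class{B}$-flat, the flat and the cotorsion modules.
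\end{enumerate}
Conversely, suppose there is a strongly compact cardinal. If the model structure in \textup{(1)} exists for all $R$ and $\class{B}$, or the one in \textup{(2)} exists for all $R$ and $\class{X}$, then WVP holds.
\end{theorem}

The theorem applies to every perfect duality pair $(\class{L},\class{A})$, symmetric or not, and $\class{L}$ then has the closure properties in (2). The next result shows that some set-theoretic assumption is needed even for the perfect duality pair of flat and injective modules, and even for the usual Gorenstein projectives.

\begin{theorem}\label{thm-counter}
Assume that there is a strongly compact cardinal and that the measurable cardinals form a set. Then there are a ring $R$ and an $R$-module $C$ with the following property. If $\class{G}$ is any class of Gorenstein projective modules which contains all Ding projective modules, then $C$ has no $\class{G}$-precover. In particular, no abelian model structure has $\class{G}$ as its cofibrant objects.
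\end{theorem}

\begin{corollary}\label{cor-independent}
If the existence of a supercompact cardinal is consistent, then ZFC neither proves nor refutes that every module over every ring has a Gorenstein projective precover. The same is true for Ding projective precovers. For unprovability, the consistency of a strongly compact cardinal is enough.
\end{corollary}

Two by-products may be of separate interest. Under WVP every cotorsion pair over every ring is complete (Theorem~\ref{thm-salce}). Under the hypothesis of Theorem~\ref{thm-counter}, the derived category of a certain ring has a cohomological Bousfield class which is not coreflective (Corollary~\ref{cor-bousfield}).

We point out what is not proved here. We do not claim cofibrant generation in parts (1) and (2) of Theorem~\ref{thm-main}. Our counterexamples use a strongly compact cardinal, and we do not know what happens in the constructible universe. The ring in Theorem~\ref{thm-counter} is noncommutative. Finally, in the presence of a strongly compact cardinal, the exact condition for Gorenstein projective precovers lies between a proper class of measurable cardinals and a proper class of $2$-strong ones, and we do not locate it further.

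See~\cite{GT} for cotorsion pairs, \cite{Hov} for their correspondence with abelian model structures, and~\cite{Kan} for large cardinals. Orthogonal classes are taken with respect to $\Ext^1$. Statements which quantify over classes are read in G\"odel--Bernays set theory with global choice, a conservative extension of ZFC.

\section{Complete cotorsion pairs}\label{sec-cotorsion}

In this section we build approximations by a transfinite inverse tower, and we use an elementary embedding to show that the tower reaches its goal. The idea of composing such an embedding with a projection, so as to obtain a homomorphism, comes from Wilson~\cite{W}. Casacuberta and Guti\'errez~\cite{CG} have applied WVP to homotopical localizations.

\begin{setup}
Fix a ring $R$. In this section the \emph{objects} are either the $R$-modules or the chain complexes of $R$-modules. We write $\V_\alpha$ for the levels of the universe $\V$.
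\end{setup}

An \emph{embedding at $\kappa$} is an elementary embedding $j\colon\V\to\N$ into a transitive class, with critical point $\kappa$. Then $\kappa$ is inaccessible, $j$ fixes each element of $\V_\kappa$, and $\V_{\kappa+1}\subseteq\N$. The cardinal $\kappa$ is \textbf{$2$-strong} if $j$ can be chosen with $\V_{\kappa+2}\subseteq\N$. For a class $\class{Z}$, it is \textbf{$\class{Z}$-strong} if for every $\theta>\kappa$ one can choose $j$ with
\[
j(\kappa)>\theta,\qquad \V_\theta\subseteq\N,\qquad j(\class{Z}\cap\V_\kappa)\cap\V_\theta=\class{Z}\cap\V_\theta .
\]
Wilson~\cite{W} proved that WVP holds if and only if there is a $\class{Z}$-strong cardinal for every class $\class{Z}$. There are then arbitrarily large ones, as one sees by passing to the class $(\class{Z}\times\{0\})\cup\{(\rho,1)\}$ for a large ordinal $\rho$.

\begin{lemma}\label{lem-tower}
Let $\class{Z}$ be a class of objects, $M$ an object, and $\kappa$ an inaccessible cardinal with $R,M\in\V_\kappa$. There is a short exact sequence $0\to M\to N\to C\to0$ with these properties.
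\begin{enumerate}
\item $N\in({}^\perp\class{Z})^\perp$, and $C$ has hereditary cardinality at most $2^\kappa$.
\item A short exact sequence $e\colon 0\to Z\to D\to C\to 0$ splits whenever there is an embedding $j$ at $\kappa$ with $e\in j(\V_\kappa)$ and $Z\in j(\class{Z}\cap\V_\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $0\to M\to N_0\to C_0\to0$ in $\V_\kappa$ with $N_0$ injective. We define an inverse system $(C_\alpha)_{\alpha\leq\kappa}$. At a limit ordinal $\alpha$, let $C_\alpha$ be the object of threads $\varprojlim_{\beta<\alpha}C_\beta$. Given $C_\alpha$, let $\class{E}_\alpha$ be the set of all short exact sequences
\[
0\to Z\to D\to C_\beta\to0\qquad(\beta\leq\alpha,\ Z\in\class{Z})
\]
which belong to $\V_\alpha$. Pull each of them back to $C_\alpha$, and let $C_{\alpha+1}$ be the fiber product over $C_\alpha$ of the resulting middle terms. Thus $C_{\alpha+1}\to C_\alpha$ is onto, and its kernel is a product of objects of $\class{Z}$. For each sequence in $\class{E}_\alpha$, the map $C_{\alpha+1}\to C_\beta$ factors through $D$.

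Put $N_\alpha=N_0\times_{C_0}C_\alpha$, $C=C_\kappa$ and $N=N_\kappa$. This gives the short exact sequence. By inaccessibility $C_\alpha\in\V_\kappa$ for $\alpha<\kappa$. So the elements of $C$ are functions $\kappa\to\V_\kappa$, which gives the bound in (1).

The rest of (1) is the dual of Eklof's lemma. Let $A\in{}^\perp\class{Z}$, take $0\to K\to P\to A\to0$ with $P$ projective, and let $f\colon K\to N$. We extend the components $K\to N_\alpha$ of $f$ to $P$, compatibly. Injectivity of $N_0$ starts the recursion, and limit stages are automatic. At a successor stage, lift $P\to N_\alpha$ to $N_{\alpha+1}$. The error on $K$ is a map into a product of objects of $\class{Z}$. It therefore extends to $P$ and can be subtracted. Hence $\Ext^1(A,N)=0$.

For (2), apply $j$ to the system. We get a system $(C'_\alpha)_{\alpha\leq j(\kappa)}$ which obeys the same recursion in $\N$, for the class $j(\class{Z}\cap\V_\kappa)$. We have $C'_\alpha=C_\alpha$ for $\alpha<\kappa$. Since $\N$ contains all threads, also $C'_\kappa=C$. By hypothesis $e$ is one of the sequences used at some stage $\alpha$ with $\kappa\leq\alpha<j(\kappa)$. So the projection $\pi\colon C'_{j(\kappa)}\to C$ factors through $D$.

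Because $j$ fixes $R$ pointwise, $x\mapsto j(x)$ is a morphism $C\to j(C)=C'_{j(\kappa)}$. For $\alpha<\kappa$ we have $j(x)(\alpha)=j(x(\alpha))=x(\alpha)$, that is, $\pi(j(x))=x$. So the identity of $C$ factors through $D$, and $e$ splits.
\end{proof}

Eklof and Shelah~\cite{ES} showed that a cotorsion pair of abelian groups can consistently fail to be complete. Cox~\cite{Cox2} used Vop\v{e}nka's principle to show that, consistently, all cotorsion pairs over hereditary rings are complete. We obtain the following.

\begin{theorem}\label{thm-salce}
Assume WVP. Then every cotorsion pair of modules, over any ring, is complete.
\end{theorem}

\begin{proof}
Let $({}^\perp\class{Z},\class{Z})$ be a cotorsion pair and $M$ a module. Apply Lemma~\ref{lem-tower} with a $\class{Z}$-strong cardinal $\kappa$ such that $R,M\in\V_\kappa$. Then $N\in\class{Z}$. Any extension of $C$ by a module in $\class{Z}$ lies in some $\V_\theta$, so it splits by part (2) of the lemma. Thus $C\in{}^\perp\class{Z}$, and $M$ has a special $\class{Z}$-preenvelope. Salce's lemma supplies the special precovers.
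\end{proof}

\section{Model structures relative to a class of modules}\label{sec-models}

Here we prove parts (1)--(3) of Theorem~\ref{thm-main}.

\begin{setup}
In this section $R$, $\class{B}$ and $\class{X}$ are as in Definition~\ref{def-main}.
\end{setup}

Two known results hold in this generality. By~\cite[Section~3]{GI}, the pair $({}^\perp\GI_{\class{B}},\GI_{\class{B}})$ is a cotorsion pair, its left class is thick, and the two classes meet in the injectives. By~\cite[Section~3]{CIS}, the pair $(\GP_{\class{X}},\GP_{\class{X}}^\perp)$ is a cotorsion pair whose right class is thick and contains $\class{X}$. Here the two classes meet in the projectives, because each module in $\GP_{\class{X}}$ embeds in a projective with cokernel in $\GP_{\class{X}}$.

By Hovey's correspondence, the model structures in parts (1) and (2) of Theorem~\ref{thm-main} therefore exist exactly when these cotorsion pairs are complete. Under WVP this is guaranteed by Theorem~\ref{thm-salce}. The next proposition finishes the proof of (2).

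\begin{proposition}\label{prop-strong}
Assume there is a proper class of $2$-strong cardinals. If $\class{X}$ is the class of projectives, or is closed under pure submodules and direct limits, then $(\GP_{\class{X}},\GP_{\class{X}}^\perp)$ is complete.
\end{proposition}

\begin{proof}
Let $\class{T}$ be the class of exact complexes $T$ of projectives with $\Hom_R(T,X)$ exact for all $X\in\class{X}$. Let $\class{Z}$ consist, up to isomorphism, of the disks $D^n(L)$ on all modules $L$, the spheres $S^n(X)$ with $X\in\class{X}$, and the spheres on the injective cogenerator $R^+=\Hom_{\mathbb{Z}}(R,\mathbb{Q}/\mathbb{Z})$.

A complex $C$ is left orthogonal to the disks exactly when its terms are projective. In that case, it is left orthogonal to all the $S^n(X)$ exactly when $\Hom_R(C,X)$ is exact. So ${}^\perp\class{Z}=\class{T}$.

If $C$ and $R$ have cardinality at most an infinite cardinal $\mu$, it suffices to test $C$ against members of $\class{Z}$ of cardinality at most $\mu$. Indeed, projectivity of $C_n$ is detected by a syzygy of that size. Also, the image of a map $C_n\to X$ lies in a pure submodule of that size. When $\class{X}$ is the class of projectives we need only test free modules $X$, and we use a free summand instead.

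Given a complex $M$, apply Lemma~\ref{lem-tower} with a $2$-strong $\kappa$ such that $R,M\in\V_\kappa$. Put $\mu=2^\kappa$, and let $j\colon\V\to\N$ be an embedding at $\kappa$ with $\V_{\kappa+2}\subseteq\N$. Every set of hereditary cardinality at most $\mu$ is coded by a well-founded relation on a subset of $\V_{\kappa+1}$, so it belongs to $j(\V_\kappa)$. Up to isomorphism, this applies to each extension of $C$ by one of the test objects $Z$ above.

We check that then $Z\in j(\class{Z}\cap\V_\kappa)$. This is clear for disks, and for spheres on $R^+$ or on a free module, since the relevant isomorphism or basis lies in $\N$. Otherwise $Z=S^n(X)$ with $X\in\class{X}$, where $\class{X}$ is closed under pure submodules and direct limits. In $\N$, the module $X$ is a directed union of pure submodules of cardinality at most $|R|+\aleph_0$. Each of these is isomorphic in $\N$ to a member of $\class{X}\cap\V_\kappa\subseteq j(\class{X}\cap\V_\kappa)$. By elementarity, $X\in j(\class{X}\cap\V_\kappa)$.

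The lemma now gives $C\in\class{T}$. By Salce's lemma, $(\class{T},\class{T}^\perp)$ is a complete cotorsion pair of complexes.

We pass to modules in the manner of J\o rgensen~\cite{Jor}. For a module $M$, choose $0\to Y\to T\to S^0(M)\to0$ with $T\in\class{T}$ and $Y\in\class{T}^\perp$. It induces an epimorphism $G=T_0/B_0T\to M$ with $G\in\GP_{\class{X}}$. Call its kernel $K$, and let $T'\in\class{T}$. The total Hom complex $\homcx(T',Y)$ is exact, so $\homcx(T',T)\to\Hom_R(T',M)$ is a quasi-isomorphism.

The kernel of $T\to S^0(G)$ is the direct sum of a bounded below exact complex and a bounded above complex of projectives. Chain maps from shifts of $T'$ to either summand are null homotopic, by building the homotopy one degree at a time. For the first summand this uses that the terms of $T'$ are projective. For the second it uses that $\Hom_R(T',P)$ is exact for projective $P$. Hence $\homcx(T',T)\to\Hom_R(T',G)$ is a quasi-isomorphism too.

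It follows that $\Hom_R(T',K)$ is exact for all $T'\in\class{T}$, which means $K\in\GP_{\class{X}}^\perp$. So $G\to M$ is a special precover.
\end{proof}

The flat case is a short reduction to the work of Gillespie and Iacob.

\begin{proof}[Proof of Theorem~\ref{thm-main}\textup{(3)}]
By~\cite[Theorem~1.1(3)]{GI}, the model structure exists if every module in $\class{B}$ is a transfinite extension of modules from some fixed subset of $\class{B}$. By~\cite[Proposition~2.8]{BGH}, that holds if $\class{B}$ is closed under pure submodules and pure quotients.

Let $\overline{\class{B}}$ be the class of right modules $B$ such that $B\otimes_RF$ is exact for every complex $F$ as in Definition~\ref{def-main}(3). It contains $\class{B}$ and defines the same Gorenstein flat modules. A pure exact sequence $0\to B'\to B\to B''\to0$ is a direct limit of split ones, so it stays exact under $H_n(-\otimes_RF)$. Thus $\overline{\class{B}}$ is closed under pure submodules and pure quotients, and we may use it in place of $\class{B}$.
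\end{proof}

\section{Derived limits and differential modules}\label{sec-tools}

This section supplies the two tools used in our counterexamples. The first computes all the Ext groups out of certain large flat modules. The second turns the vanishing of these groups into total acyclicity.

\begin{setup}
From now on $k=\mathbb{F}_2$, unadorned tensor products are over $k$, and $\delta$ is a strongly compact cardinal. So $\delta$ is regular, and every $\delta$-complete filter extends to a countably complete ultrafilter.
\end{setup}

\subsection{Derived limits}
A poset is \emph{$\delta$-directed} if each subset of cardinality less than $\delta$ has an upper bound. For an inverse system $G$, the groups $\varprojlim^nG$ are the cohomology of the complex with terms $\prod_{i_0\leq\dots\leq i_n}G_{i_0}$. If $(P_i)$ is a directed system of projective modules, then the modules $\bigoplus_{i_0\leq\dots\leq i_n}P_{i_0}$ form a projective resolution of its direct limit. So
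\begin{equation}\label{eq-ext}
\Ext^n(\varinjlim P_i,N)\cong{\varprojlim}^n\Hom(P_i,N);
\end{equation}
see~\cite{Jen}. For other uses of large cardinals to make derived limits vanish, see~\cite{BLH}.

We write $k[\Omega]$ for the vector space with basis a set $\Omega$. If $\Omega$ is pointed, $k\langle\Omega\rangle$ is the quotient by the span of the base point.

\begin{lemma}\label{lem-limits}
Consider inverse systems over a $\delta$-directed poset $\Lambda$.
\begin{enumerate}
\item For a system $G$ of vector spaces and $n\geq0$, the functor $V\mapsto\varprojlim^n(G\otimes V)$ preserves direct sums.
\item For a system $\Omega$ of pointed sets, $\varprojlim k\langle\Omega\rangle=k\langle\varprojlim\Omega\rangle$, and $\varprojlim^nk\langle\Omega\rangle=0$ for $n\geq1$. Adjoining base points gives the same for $k[\Omega]$ in the unpointed case.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with $n=0$. The components of a thread in $G\otimes V$ have finite supports with respect to a basis of $V$, and these supports increase with the index. Countable subsets of $\Lambda$ are bounded, so the union of the supports is finite. This gives (1) for $n=0$.

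In the same way, for a thread $(x_i)$ in $k\langle\Omega\rangle$ the size of the support of $x_i$ is nondecreasing and bounded. Once it is maximal, the transition maps restrict to bijections between the supports. So $(x_i)$ is a finite sum of threads of $\Omega$. Finitely many distinct threads are already distinct at some index, so this expression is unique.

The sets $\{h\in\Lambda: h\geq i\}$ generate a $\delta$-complete filter. Extend it to a countably complete ultrafilter $\class{U}$, and write ${}^*G$ for the levelwise ultrapower of a system by $\class{U}$. We claim that
\begin{equation}\label{eq-kill}
\text{the diagonal map $G\to{}^*G$ induces zero on ${\varprojlim}^n$ for $n\geq1$.}
\end{equation}
Given an $n$-cocycle $c$, let $b(i_0,\dots,i_{n-1})\in{}^*G_{i_0}$ be the class of the function $h\mapsto c(i_0,\dots,i_{n-1},h)$, which is defined almost everywhere. The cocycle identity at $(i_0,\dots,i_n,h)$ says that $db=c$ in ${}^*G$. This proves the claim.

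The natural maps ${}^*G\otimes{}^*V\to{}^*(G\otimes V)$ and $k\langle{}^*\Omega\rangle\to{}^*(k\langle\Omega\rangle)$ are isomorphisms. They are onto because, by countable completeness, tensor rank and size of support are constant almost everywhere. They are one-to-one because finitely many independent, respectively distinct, elements of an ultrapower are so almost everywhere. (For independence we use that $k$ is finite.)

Now let $n\geq1$. A linear retraction ${}^*V\to V$ shows that $G\otimes V\to{}^*G\otimes V$ factors through ${}^*(G\otimes V)$. By~\eqref{eq-kill} we get an exact sequence, natural in $V$,
\[
{\varprojlim}^{n-1}({}^*G\otimes V)\to{\varprojlim}^{n-1}\bigl(({}^*G/G)\otimes V\bigr)\to{\varprojlim}^n(G\otimes V)\to0 .
\]
So (1) follows by induction on $n$, for all systems at once.

For (2), let ${}^*\Omega/\Omega$ be obtained by collapsing $\Omega$ to the base point. From~\eqref{eq-kill} we get an exact sequence
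\[
{\varprojlim}^{n-1}k\langle{}^*\Omega\rangle\to{\varprojlim}^{n-1}k\langle{}^*\Omega/\Omega\rangle\to{\varprojlim}^nk\langle\Omega\rangle\to0 .
\]
A thread of ${}^*\Omega/\Omega$ other than the base thread avoids the base point from some index on, so it lifts to a thread of ${}^*\Omega$. Hence the first map is onto when $n=1$, and $\varprojlim^1k\langle\Omega\rangle=0$. For $n\geq2$ the middle term vanishes by induction.
\end{proof}

\subsection{Differential modules}
Let $B$ be a $k$-algebra and let $B[\eps]$ be its ring of dual numbers. We regard $B$-modules as $B[\eps]$-modules killed by $\eps$. For a $B[\eps]$-module $N$, put $H(N)=\ker\eps/\operatorname{im}\eps$.

Given $B[\eps]$-modules $Z$ and $N$, let $[Z,N]$ be the complex which is $\Hom_B(Z,N)$ in every degree, with differential $f\mapsto\eps f+f\eps$. Its cycles are the $B[\eps]$-linear maps, and its boundaries induce zero on $H$.

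For a $B$-module $X$, choose a projective resolution $(P_n,d)$ and let $\widetilde{X}=\bigoplus_nP_n$, with $\eps$ acting as $d$. The augmentation $\widetilde{X}\to X$ is an isomorphism on $H$. Folding a complex into a periodic one is a standard device; compare~\cite{Z,DH}.

\begin{lemma}\label{lem-fold}
Let $X$ be a $B$-module and $N$ a $B[\eps]$-module.
\begin{enumerate}
\item There is an exact complex $T$ of projective $B[\eps]$-modules, with all cycles isomorphic to $\widetilde{X}$, such that $\Hom_{B[\eps]}(T,N)\cong[\widetilde{X},N]$ naturally in $N$. In particular, the homology of $[\widetilde{X},N]$ is $\Ext^1_{B[\eps]}(\widetilde{X},N)$.
\item If $\eps N=0$, this homology is $\prod_{n\geq0}\Ext^n_B(X,N)$.
\item If $H(N)=0$, then $[\widetilde{X},N]$ is exact.
\end{enumerate}
\end{lemma}

\begin{proof}
Let every term of $T$ be $B[\eps]\otimes_B\widetilde{X}$, with differential $\eps\otimes1+1\otimes d$. It sends $1\otimes x+\eps\otimes y$ to $1\otimes dx+\eps\otimes(x+dy)$. This vanishes exactly when $x=dy$, in which case our element is the image of $1\otimes y$. So $T$ is exact. The cokernel of its differential is $\widetilde{X}$, and adjunction gives (1). Part (2) is immediate.

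For (3), let $f=(f_n\colon P_n\to N)$ be a cycle. We construct maps $h_n\colon P_n\to N$ with $f_n=\eps h_n+h_{n-1}d$, starting from $h_{-1}=0$. By induction,
\[
\eps(f_n+h_{n-1}d)=f_{n-1}d+(f_{n-1}+h_{n-2}d)d=0 .
\]
So $f_n+h_{n-1}d$ maps into $\eps N$, and $h_n$ exists because $P_n$ is projective.
\end{proof}

\begin{lemma}\label{lem-cofold}
Each $B$-module $Y$ embeds in a $B[\eps]$-module $\widehat{Y}$ with $H(\widehat{Y}/Y)=0$ and with the following property. The module $\widehat{Y}$ is a cycle of an exact complex $I$ of injective $B[\eps]$-modules such that $\Hom_{B[\eps]}(Z,I)\cong[Z,\widehat{Y}]$ for all $Z$, and this complex is exact when $Z$ is injective.
\end{lemma}

\begin{proof}
Let $\widehat{Y}$ be the product of the terms of an injective resolution of $Y$, with $\eps$ acting as the differential. Put $I=[B[\eps],\widehat{Y}]$. Its terms are injective $B[\eps]$-modules, its cycles are copies of $\widehat{Y}$, and the isomorphism is adjunction.

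Suppose $Z$ is $B[\eps]$ or is of the form $\Hom_B(B[\eps],Z')$. Then $Z$ has a $B$-linear endomorphism $h$ with $\eps h+h\eps=1$. So any cycle $f$ of $[Z,\widehat{Y}]$ is the boundary of $fh$. Finally, every injective $B[\eps]$-module is a summand of one of the second form.
\end{proof}

\section{A module with no Gorenstein projective precover}\label{sec-counter}

We turn to Theorem~\ref{thm-counter}. The plan is to equip a functor $\Ext^1_R(-,M)$, restricted to the Gorenstein projectives, with natural operations which can be iterated transfinitely without ever repeating a value. A precover would bound the length of such an iteration. This resembles the Gaifman--Hales theorem that there is no free complete Boolean algebra on countably many generators.

\begin{setup}
In this section we also assume that the measurable cardinals form a set. Fix a cardinal $\nu\geq\delta$ above all of them.
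\end{setup}

In degree zero, part (2) of the next lemma is a version of \L o\'s's theorem on slender groups; see~\cite[Chapter~III]{EM}.

\begin{lemma}\label{lem-los}
Let $W$ be a vector space of cardinality $\lambda=2^\rho$, where $\rho\geq\nu$, and let $E=\End_k(W)$. For a vector space $U$, consider the $E$-module $P=\Hom_k(U,W)$.
\begin{enumerate}
\item For each $E$-module $N$ and $n\geq0$, the functor $V\mapsto\Ext^n_E(P,N\otimes V)$ preserves direct sums.
\item Evaluation is an isomorphism $U\to\Hom_E(P,W)$, and $\Ext^n_E(P,W)=0$ for $n\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis $I$ of $U$, so that $P=W^I$. Let $\Lambda$ be the set of partitions of $I$ into at most $\lambda$ nonempty blocks, ordered by refinement. It is $\delta$-directed because $\lambda^\delta=\lambda$. The module $P$ is the directed union of the submodules $W^Q$ of functions constant on the blocks of $Q\in\Lambda$.

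Since $\dim W=\lambda$, the space $k[Q]$ is isomorphic to a summand of $W$. So $W^Q=\Hom_k(k[Q],W)$ is a summand of $E$, and thus is finitely generated projective. Now (1) follows from~\eqref{eq-ext} and Lemma~\ref{lem-limits}(1).

The evaluation map in (2) is an isomorphism when $U=W$, hence also for summands of $W$. So $\Hom_E(W^Q,W)=k[Q]$, and the transition maps send a block to the block containing it. By~\eqref{eq-ext} and Lemma~\ref{lem-limits}(2), the higher Ext groups vanish and $\Hom_E(P,W)=k[\varprojlim Q]$.

A thread in $\varprojlim Q$ is a coherent choice of one block from each partition. This is the same as a $\lambda^+$-complete ultrafilter on $I$. No measurable cardinal exceeds $\lambda$, so the ultrafilter is principal. Hence $\varprojlim Q=I$.
\end{proof}

\subsection{The algebra $B$}
Fix a vector space $W$ of cardinality $2^\nu$, and put
\[
A=\End_k(W),\qquad J=\Hom_k(A,k),\qquad E=\End_k(J).
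\]
Here $J$ is an injective left $A$-module, with $\Hom_A(N,J)\cong\Hom_k(N,k)$ for all $N$. Its module structure is a ring homomorphism $A\to E$. As $|J|=2^{\dim A}$, Lemma~\ref{lem-los} applies both to $W$ over $A$ and to $J$ over $E$. Let
\[
B=\begin{pmatrix}A&0\\E\oplus E&E\end{pmatrix}.
\]
A $B$-module is a quadruple $(X_1,X_2,a,b)$, where $X_1$ is an $A$-module, $X_2$ is an $E$-module, and $a,b\colon X_1\to X_2$ are $A$-linear. Define
\[
M=(J,0,0,0),\qquad M'=(J\oplus J,\,J,\,\mathrm{pr}_1,\,\mathrm{pr}_2).
\]
Let $p,q\colon M'\to M$ be the epimorphisms given by $\mathrm{pr}_1$ and $\mathrm{pr}_2$, and put $Y=\ker q$.

For a $B$-module $X$ and a vector space $V$ we have natural isomorphisms
\begin{equation}\label{eq-adj}
\begin{aligned}
\Ext^n_B(X,M\otimes V)&\cong\Ext^n_A(X_1,J\otimes V),\\
\Ext^n_B(X,M'\otimes V)&\cong\Ext^n_E(X_2,J\otimes V).
\end{aligned}
\end{equation}
These are clear for $n=0$. They follow for all $n$ because $X\mapsto X_1$ and $X\mapsto X_2$ are exact and preserve projectives. For $n=0$, the maps $p_*$ and $q_*$ send $f\colon X_2\to J\otimes V$ to $fa$ and $fb$.

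Let $\kappa$ be an infinite cardinal. For each ordinal $\gamma$ with $0<\gamma<\kappa$, choose an ultrafilter $\class{D}_\gamma$ on $\gamma$ containing all nonempty final segments. The elements of $J$ are functions with values in the finite field $k$. So taking pointwise limits along $\class{D}_\gamma$ defines an $A$-linear map $J^\gamma\to J$, and thus a $B$-linear map $\ell_\gamma\colon M^\gamma\to M$.

\begin{proposition}\label{prop-X}
There is a $B$-module $X$, depending on $\kappa$, with the following properties.
\begin{enumerate}
\item $\Ext^n_B(X,M)=0=\Ext^n_B(X,M')$ for $n\geq1$.
\item $\Ext^n_B(X,Y\otimes V)=0$ for all $n\geq0$ and all vector spaces $V$. In particular, $q_*\colon\Hom_B(X,M')\to\Hom_B(X,M)$ is bijective.
\item There are pairwise distinct maps $\psi_\gamma\in\Hom_B(X,M)$, for $\gamma<\kappa$, such that
\[
\psi_\gamma=p_*\,q_*^{-1}\,(\ell_\gamma)_*\bigl((\psi_\xi)_{\xi<\gamma}\bigr)\qquad(0<\gamma<\kappa).
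\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_1=W^\kappa$ and $\Theta=\Hom_A(X_1,J)$. When we identify $\Theta$ with $\Hom_k(X_1,k)$, the map $(\ell_\gamma)_*$ becomes the pointwise limit along $\class{D}_\gamma$. Fix a nonzero linear functional $\omega$ on $W$, and define elements of $\Theta$ by
\[
\psi_\xi(x)=\omega(x_\xi),\qquad \chi_\gamma=(\ell_\gamma)_*\bigl((\psi_\xi)_{\xi<\gamma}\bigr).
\]
The $\psi_\xi$ are distinct.

For $\eta<\kappa$, choose $x^\eta\in X_1$ with $\omega(x^\eta_\xi)=1$ exactly when $\xi\geq\eta$. Then $\chi_\gamma(x^\eta)=1$ exactly when $\eta<\gamma$. So among finitely many of the $\chi_\gamma$, the one of largest index is the only one not vanishing on a suitable $x^\eta$. Hence the $\chi_\gamma$ are linearly independent. We may therefore choose a $k$-linear map $\tau\colon\Theta\to\Theta$ with $\tau(\chi_\gamma)=\psi_\gamma$ for $0<\gamma<\kappa$.

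Now view the elements of $\Theta$ as $A$-linear maps $X_1\to J$ again. Put $X_2=\Hom_k(\Theta,J)$, and define $A$-linear maps $a,b\colon X_1\to X_2$ by
\[
a(x)(\theta)=(\tau\theta)(x),\qquad b(x)(\theta)=\theta(x).
\]
This defines $X$. Part (1) follows from~\eqref{eq-adj}, the injectivity of $J$ over $A$, and Lemma~\ref{lem-los}(2).

The same lemma shows that $\Hom_E(X_2,J)$ is a copy of $\Theta$, consisting of the evaluations $\mathrm{ev}_\theta$. We have $\mathrm{ev}_\theta\circ b=\theta$ and $\mathrm{ev}_\theta\circ a=\tau\theta$. So $q_*$ is bijective and $p_*q_*^{-1}=\tau$, which proves (3).

We now know that $\Ext^n_B(X,M'\otimes V)\to\Ext^n_B(X,M\otimes V)$ is bijective for all $n$ when $V=k$. By~\eqref{eq-adj} and Lemma~\ref{lem-los}(1), both sides preserve direct sums in $V$. So the map is bijective for every $V$, and the long exact sequence gives (2).
\end{proof}

\subsection{The ring $R$}
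Put
\[
R=\begin{pmatrix}B[\eps]&Y\\0&k\end{pmatrix}.
\]
An $R$-module is a pair $(N,V)$, consisting of a $B[\eps]$-module and a vector space, together with a $B[\eps]$-linear map $Y\otimes V\to N$. We identify a $B[\eps]$-module $N$ with $(N,0)$. Then $\Hom_R(Z,(N,V))=\Hom_{B[\eps]}(Z,N)$ for each $B[\eps]$-module $Z$. As a left module, $R=B[\eps]\oplus(Y,k)$. In particular, projective $B[\eps]$-modules are projective over $R$.

\begin{lemma}\label{lem-perp}
If $G$ is a Gorenstein projective $R$-module, then $\Ext^i_R(G,Y)=0$ for all $i\geq1$.
\end{lemma}

\begin{proof}
In the short exact sequence $0\to Y\to(Y,k)\to(0,k)\to0$, the middle term is projective. The last term is injective, since it represents the exact functor $(N,V)\mapsto\Hom_k(V,k)$. So $\Hom_R(T,Y)$ is exact for every totally acyclic complex $T$ of projectives.
\end{proof}

\begin{lemma}\label{lem-ding}
For $X$ as in Proposition~\ref{prop-X}, the $R$-module $\widetilde{X}$ is Ding projective. Moreover, $\Ext^1_R(\widetilde{X},N)\cong\prod_n\Ext^n_B(X,N)$, naturally in the $B$-module $N$.
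\end{lemma}

\begin{proof}
The complex $T$ of Lemma~\ref{lem-fold} is an exact complex of projective $R$-modules. This gives the formula.

Let $(N,V)$ be a flat $R$-module. It is a direct limit of free modules, so there is a short exact sequence $0\to Y\otimes V\to N\to N'\to0$ in which $N'$ is a direct limit of free $B[\eps]$-modules. Thus $H(N')=0$, and $[\widetilde{X},N']$ is exact by Lemma~\ref{lem-fold}(3). The complex $[\widetilde{X},Y\otimes V]$ is exact by Lemma~\ref{lem-fold}(2) and Proposition~\ref{prop-X}(2). As $\widetilde{X}$ is projective over $B$, it follows that $\Hom_R(T,(N,V))\cong[\widetilde{X},N]$ is exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-counter}]
Choose a short exact sequence $0\to M\to I\to C\to0$ with $I$ an injective $R$-module. Suppose that $G\to C$ is a $\class{G}$-precover, and let $\phi\in\Ext^1_R(G,M)$ be the class obtained by pulling back along it. For $G'\in\class{G}$, every element of $\Ext^1_R(G',M)$ comes from a map $G'\to C$. So it equals $f^*\phi$ for some $f\colon G'\to G$.

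Take an infinite cardinal $\kappa>|\Ext^1_R(G,M)|$, with maps $\ell_\gamma$ and a module $X$ as above. For Gorenstein projective $G'$, Lemma~\ref{lem-perp} shows that $q_*\colon\Ext^1_R(G',M')\to\Ext^1_R(G',M)$ is bijective. Since Ext preserves products in the second variable, we get operations
\[
t_\gamma=p_*\,q_*^{-1}\,(\ell_\gamma)_*\colon\ \Ext^1_R(G',M)^\gamma\to\Ext^1_R(G',M)\qquad(0<\gamma<\kappa),
\]
which are natural in $G'$. Define $\phi_0=\phi$ and $\phi_\gamma=t_\gamma((\phi_\xi)_{\xi<\gamma})$.

By Lemma~\ref{lem-ding} we have $\widetilde{X}\in\class{G}$. Together with Proposition~\ref{prop-X}(1), that lemma also identifies $\Ext^1_R(\widetilde{X},N)$ with $\Hom_B(X,N)$ for $N=M,\,M',\,M^\gamma$, compatibly with $p$, $q$ and $\ell_\gamma$. So the $\psi_\gamma$ are distinct elements of $\Ext^1_R(\widetilde{X},M)$ satisfying $\psi_\gamma=t_\gamma((\psi_\xi)_{\xi<\gamma})$.

Choose $f\colon\widetilde{X}\to G$ with $f^*\phi=\psi_0$. By naturality and induction, $f^*\phi_\gamma=\psi_\gamma$ for all $\gamma<\kappa$. So the $\phi_\gamma$ are distinct, contrary to the choice of $\kappa$.

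The last assertion of the theorem holds because the cofibrant objects of an abelian model structure form a precovering class.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-independent}]
Let $\delta$ be strongly compact. If there is no inaccessible cardinal above $\delta$, then the hypothesis of Theorem~\ref{thm-counter} holds. Otherwise it holds in $\V_\theta$, where $\theta$ is the least such cardinal. So neither statement is provable.

If $\delta$ is supercompact, then it is strongly compact, and $\V_\delta$ is a model of ZFC with a proper class of $2$-strong cardinals~\cite[\S26]{Kan}. Both statements hold there by Proposition~\ref{prop-strong}.
\end{proof}

Casacuberta, Guti\'errez and Rosick\'y~\cite{CGR} asked whether localizing subcategories of stable homotopy categories are always coreflective, and derived this from Vop\v{e}nka's principle. The special case of cohomological Bousfield classes is recorded as open in~\cite{BCHSZ}. For derived categories of noncommutative rings, our construction gives a consistent negative answer.

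\begin{corollary}\label{cor-bousfield}
Under the hypothesis of Theorem~\ref{thm-counter}, the localizing subcategory $\{Z:\mathbf{R}\!\Hom_B(Z,Y)=0\}$ of the derived category $\mathbf{D}(B)$ is not coreflective.
\end{corollary}

\begin{proof}
On this subcategory $q_*$ is invertible, so the operations $t_\gamma$ act naturally on $\Hom_{\mathbf{D}(B)}(-,M)$. The subcategory contains every module $X$ from Proposition~\ref{prop-X}. The proof of Theorem~\ref{thm-counter} now applies to a coreflection $\phi\colon G\to M$.
\end{proof}

\section{Necessity of the weak Vop\v{e}nka principle}\label{sec-converse}

It remains to prove the converse in Theorem~\ref{thm-main}. We linearize a counterexample to WVP, as Prze\'zdziecki~\cite{P} does in his almost full embedding of graphs into abelian groups. The extra ingredient is Lemma~\ref{lem-limits}, which controls the higher Ext groups. The choice of structures below is inspired by the nonreflective subcategories of Ad\'amek, Rosick\'y and Trnkov\'a~\cite{ART}.

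\begin{setup}
We keep the strongly compact cardinal $\delta$, but drop the assumption on measurable cardinals. A \emph{structure} is a possibly empty set with two binary relations. Homomorphisms preserve both relations.
\end{setup}

\begin{lemma}\label{lem-embed}
There are a $k$-algebra $B$ and a functor $F$ from structures to $B$-modules such that, naturally in $\Gamma$ and $\Gamma'$,
\[
\Hom_B(F\Gamma,F\Gamma')\cong k[\Hom(\Gamma,\Gamma')],\qquad\Ext^n_B(F\Gamma,F\Gamma')=0\quad(n\geq1).
\]
Moreover, $F$ preserves injections and $|F\Gamma|\geq|\Gamma|$.
\end{lemma}

\begin{proof}
Let $u,v$ range over the structures whose underlying set is a cardinal less than $\delta$. Let $B$ be obtained by adjoining a unit to $\bigoplus_{u,v}k[\Hom(u,v)]$, where $f\cdot g=g\circ f$ if this is defined and $f\cdot g=0$ otherwise. Put $F\Gamma=\bigoplus_uk[\Hom(u,\Gamma)]$, with $B$ acting by precomposition. The last two assertions are clear.

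The module $Fv=B\cdot\mathrm{id}_v$ is projective, and $\Hom_B(Fv,F\Gamma')=k[\Hom(v,\Gamma')]$. The substructures $\Gamma_i\subseteq\Gamma$ of cardinality less than $\delta$ form a $\delta$-directed poset. We have $F\Gamma=\varinjlim F\Gamma_i$ and $\Hom(\Gamma,\Gamma')=\varprojlim\Hom(\Gamma_i,\Gamma')$. Now apply~\eqref{eq-ext} and Lemma~\ref{lem-limits}(2).
\end{proof}

\begin{theorem}\label{thm-converse}
Assume there is a strongly compact cardinal and WVP fails. Then there are a class $\class{X}$ of $B[\eps]$-modules containing the projectives, and a class $\class{B}$ containing the injectives, such that neither $(\GP_{\class{X}},\GP_{\class{X}}^\perp)$ nor $({}^\perp\GI_{\class{B}},\GI_{\class{B}})$ is complete.
\end{theorem}

\begin{proof}
Let $(\Gamma_\alpha)$ be a counterexample to WVP, where a graph is a set with one binary relation. These graphs are pairwise nonisomorphic. So after passing to a subsequence, we may assume their cardinalities are infinite and strictly increasing.

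Let $Z_\alpha$ be $\Gamma_\alpha$ with $\neq$ as second relation. Let $K_\beta$ be $\Gamma_\beta$ with the total relation as second relation. Put
\[
N_\beta=K_\beta\sqcup\coprod_{\gamma<\beta}Z_\gamma .
\]
A homomorphism $Z_\alpha\to N_\beta$ lands in a single summand. There is one into $K_\beta$ if $\alpha\geq\beta$, and none otherwise. A homomorphism into $Z_\gamma$ is an injective map of graphs, so it forces $\alpha=\gamma$ and is the identity. Thus for all $\alpha$ and $\beta$ there is exactly one homomorphism $Z_\alpha\to N_\beta$. It is injective when $\alpha<\beta$.

Put $M=F\emptyset$, $X_\alpha=FZ_\alpha/M$ and $Y_\beta=FN_\beta$. There is also exactly one homomorphism $\emptyset\to N_\beta$. So Lemma~\ref{lem-embed} gives $\Ext^n_B(X_\alpha,Y_\beta)=0$ for all $n\geq0$. By Lemma~\ref{lem-fold}, both $[\widetilde{X}_\alpha,Y_\beta]$ and $[\widetilde{X}_\alpha,\widehat{Y}_\beta]$ are exact.

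Let $\class{X}$ consist of the projectives and the $Y_\beta$. Let $\class{B}$ consist of the injectives and the $\widetilde{X}_\alpha$. Lemmas~\ref{lem-fold} and~\ref{lem-cofold} show that $\widetilde{X}_\alpha\in\GP_{\class{X}}$ and $\widehat{Y}_\beta\in\GI_{\class{B}}$. So each of the two classes $\class{V}=\GP_{\class{X}}^\perp$ and $\class{V}=\GI_{\class{B}}$ has these properties:
\begin{itemize}
\item $\Ext^1_{B[\eps]}(\widetilde{X}_\alpha,V)=0$ for all $\alpha$ and all $V\in\class{V}$;
\item for each $\beta$, the class $\class{V}$ contains a module $Y'_\beta\supseteq Y_\beta$ with $H(Y'_\beta/Y_\beta)=0$.
\end{itemize}
We show that $M$ has no $\class{V}$-preenvelope.

Suppose $u\colon M\to V$ is one. Fix $\alpha$ and put $\beta=\alpha+1$. Pull back $0\to M\to FZ_\alpha\to X_\alpha\to0$ along $\widetilde{X}_\alpha\to X_\alpha$, to get
\[
0\to M\to D\to\widetilde{X}_\alpha\to0 .
\]
The map $D\to FZ_\alpha$ is an isomorphism on $H$. So the composite $g\colon D\to FZ_\alpha\to Y_\beta\to Y'_\beta$ is injective on $H$.

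By the first property, $u$ extends to $v\colon D\to V$. Since $u$ is a preenvelope, $g|_M=wu$ for some $w\colon V\to Y'_\beta$. Then $g-wv$ factors through a $B[\eps]$-linear map $\widetilde{X}_\alpha\to Y'_\beta$. That map is a boundary in the exact complex $[\widetilde{X}_\alpha,Y'_\beta]$, so it induces zero on $H$.

Therefore $H(g)=H(w)H(v)$, and $H(v)$ is injective. This gives $|V|\geq|FZ_\alpha|\geq|\Gamma_\alpha|$ for every $\alpha$, which is impossible.
\end{proof}

Left modules over $B[\eps]$ are right modules over its opposite ring. So Theorem~\ref{thm-converse}, together with the discussion opening Section~\ref{sec-models}, completes the proof of Theorem~\ref{thm-main}. It also shows that, given a strongly compact cardinal, WVP is equivalent to the completeness of all cotorsion pairs over all rings.

\begin{thebibliography}{99}

\bibitem{ART} J. Ad\'amek, J. Rosick\'y and V. Trnkov\'a, \emph{Are all limit-closed subcategories of locally presentable categories reflective?}, Lecture Notes in Math. 1348, Springer, 1988, 1--18.

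\bibitem{BCHSZ} T. Barthel, N. Castellana, D. Heard, B. Sanders and C. Zou, \emph{Local Bousfield classes via homological support}, arXiv:2608.26876.

\bibitem{BP} V. Becerril and M. A. P\'erez, \emph{Cotorsion pairs and model structures induced by resolution dimensions relative to Frobenius pairs}, arXiv:2609.07522.

\bibitem{BLH} J. Bergfalk and C. Lambie-Hanson, \emph{Simultaneously vanishing higher derived limits}, arXiv:1907.11744.

\bibitem{BGH} D. Bravo, J. Gillespie and M. Hovey, \emph{The stable module category of a general ring}, arXiv:1405.5768.

\bibitem{CG} C. Casacuberta and J. J. Guti\'errez, \emph{Homotopy reflectivity is equivalent to the weak Vop\v{e}nka principle}, arXiv:2410.21244.

\bibitem{CGR} C. Casacuberta, J. J. Guti\'errez and J. Rosick\'y, \emph{Are all localizing subcategories of stable homotopy categories coreflective?}, Adv. Math. 252 (2014).

\bibitem{CIS} M. Cort\'es-Izurdiaga and J. \v{S}aroch, \emph{The cotorsion pair generated by the Gorenstein projective modules and $\lambda$-pure-injective modules}, arXiv:2104.08602.

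\bibitem{Cox1} S. Cox, \emph{Maximum deconstructibility in module categories}, arXiv:2012.11084.

\bibitem{Cox2} S. Cox, \emph{Salce's problem on cotorsion pairs is independent of ZFC}, Bull. Lond. Math. Soc. 54 (2022).

\bibitem{Cox3} S. Cox, \emph{Vop\v{e}nka's Principle, Maximum Deconstructibility, and singly-generated torsion classes}, arXiv:2412.19380.

\bibitem{DH} G. Dai and J. Hu, \emph{Gorenstein and Ding injectivity over coherent rings}, arXiv:2611.29347.

\bibitem{EM} P. C. Eklof and A. H. Mekler, \emph{Almost free modules}, revised edition, North-Holland, 2002.

\bibitem{ES} P. C. Eklof and S. Shelah, \emph{On the existence of precovers}, Illinois J. Math. 47 (2003).

\bibitem{EIP} S. Estrada, A. Iacob and M. A. P\'erez, \emph{Model structures and relative Gorenstein flat modules and chain complexes}, arXiv:1709.00658.

\bibitem{G} J. Gillespie, \emph{Duality pairs and stable module categories}, arXiv:1710.09906.

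\bibitem{GI} J. Gillespie and A. Iacob, \emph{Duality pairs, generalized Gorenstein modules, and Ding injective envelopes}, arXiv:2105.01770.

\bibitem{GT} R. G\"obel and J. Trlifaj, \emph{Approximations and endomorphism algebras of modules}, second edition, De Gruyter, 2012.

\bibitem{HJ} H. Holm and P. J\o rgensen, \emph{Cotorsion pairs induced by duality pairs}, J. Commut. Algebra 1 (2009).

\bibitem{Hov} M. Hovey, \emph{Cotorsion pairs, model category structures, and representation theory}, Math. Z. 241 (2002).

\bibitem{Jen} C. U. Jensen, \emph{Les foncteurs d\'eriv\'es de $\varprojlim$ et leurs applications en th\'eorie des modules}, Lecture Notes in Math. 254, Springer, 1972.

\bibitem{Jor} P. J\o rgensen, \emph{Existence of Gorenstein projective resolutions and Tate cohomology}, J. Eur. Math. Soc. 9 (2007).

\bibitem{Kan} A. Kanamori, \emph{The higher infinite}, second edition, Springer, 2009.

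\bibitem{P} A. J. Prze\'zdziecki, \emph{An almost full embedding of the category of graphs into the category of abelian groups}, Adv. Math. 257 (2014).

\bibitem{SS} J. \v{S}aroch and J. \v{S}\v{t}ov\'{\i}\v{c}ek, \emph{Singular compactness and definability for $\Sigma$-cotorsion and Gorenstein modules}, arXiv:1804.09080.

\bibitem{W} T. M. Wilson, \emph{The large cardinal strength of Weak Vop\v{e}nka's Principle}, arXiv:1907.00284.

\bibitem{Z} C. Zhang, \emph{Two-sided coherent algebras over any field with $\mathcal{PGF}(R)\subsetneq\mathcal{GP}(R)$}, arXiv:2608.18722.

\end{thebibliography}

\end{document}
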